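\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomial growth and Ollivier curvature]{Polynomial volume growth for graphs with non-negative Ollivier curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a graph of bounded degree with non-negative Ollivier curvature has polynomial volume growth at every vertex, with constants depending only on the degree bound. Earlier work gave subexponential growth. We also show that the entropy of the random walk grows at most logarithmically, and that on finite graphs the stationary walk is diffusive. These results follow from a pointwise $\ell^p$ estimate, valid for all $p>1$, for the gradient of the heat semigroup along an edge. The proofs use Stein's argument with a pseudo-gradient, in an edge-symmetrized form resembling that of Chen, Coulhon and Hua, taken at the endpoint $p=1$ and run along a coupling.
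\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Bishop's inequality, a complete $n$-dimensional Riemannian manifold with non-negative Ricci curvature satisfies
\[
\mathrm{vol}(B(x,r))\le \omega_n r^n,\quad \forall r>0.
\]
Brownian motion on such a manifold is diffusive, and its entropy grows at most logarithmically. Ollivier \cite{Oll09} used optimal transport to define Ricci curvature for Markov chains, and he asked in \cite{Oll10} what remains of volume comparison in that setting.

Ollivier's condition contains no dimension parameter. On a graph, the natural substitute is a bound on the degree. This leads to the following problem: \emph{does every graph of bounded degree with non-negative Ollivier curvature have polynomial growth?} Subexponential bounds were obtained recently in \cite{HM25,Zhou26}. In this paper we answer the question affirmatively.

We first fix the framework and then describe the results.

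\subsection{Setting}
We work with weighted graphs $G=(V,E,\nu,\mu)$ as in \cite{CCH20}. The graph $(V,E)$ is connected, locally finite and without loops, and it has at least two vertices. The weights $\nu_x$ on vertices and $\mu_{xy}=\mu_{yx}$ on edges are positive, and $\mu_{xy}=0$ if $x\not\sim y$. We write $d$ for the combinatorial distance and $B(x,r)$ for the closed ball. Put $q(x,y):=\mu_{xy}/\nu_x$ and
\[
\Delta f(x):=\sum_y q(x,y)(f(x)-f(y)),\qquad |Df|(\{x,y\}):=|f(x)-f(y)|.
\]
The Laplacian is assumed to be bounded, and time is scaled so that
\begin{equation}\label{BLap}\tag{$BLap$}
\sum_y q(x,y)\le 1,\quad \forall x\in V.
\end{equation}
We also assume that, for some $\eta>0$,
\begin{equation}\label{Ell}\tag{$Ell$}
q(x,y)\ge\eta,\quad \forall x\sim y.
\end{equation}
Each vertex then has at most $1/\eta$ neighbors. Let $P_t:=e^{-t\Delta}$, let $(Z_t)$ be the associated continuous time random walk, and let $p_t(x,z):=\PP_x(Z_t=z)$.

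For $h\in(0,1]$, let $m_x^h$ be the probability measure that gives mass $hq(x,y)$ to each $y\sim x$ and the remaining mass to $x$. Let $W$ be the $L^1$ transportation distance for $d$. The graph has \emph{non-negative Ollivier curvature} if
\begin{equation}\label{Oll}\tag{$Oll$}
\text{for all $x\sim y$ there is $h\in(0,1]$ such that }W(m_x^h,m_y^h)\le1.
\end{equation}
By convexity, the inequality then holds for all smaller $h$. This covers Ollivier's definition with any amount of laziness, as well as the variants in \cite{LLY11,MW19}. We call $G$ \emph{admissible} if it satisfies \eqref{BLap}, \eqref{Ell} and \eqref{Oll}.

Some statements require in addition that, for some $A\ge1$,
\begin{equation}\label{BM}\tag{$BM$}
\nu_x\le A\nu_y,\quad\forall x,y\in V.
\end{equation}
The main case is an unweighted graph with degrees at most $d_{\max}$. We take $\mu\equiv1$, and either $\nu=\deg$ (the normalized Laplacian) or $\nu\equiv d_{\max}$ (the combinatorial Laplacian). Then \eqref{BLap}, \eqref{Ell} and \eqref{BM} hold with $\eta=1/d_{\max}$ and $A=d_{\max}$.

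\medskip
\noindent{\bf Notation:} The letters $c$ and $C$ stand for positive constants that depend only on $\eta$ and may vary between occurrences. Any further dependence is shown by a subscript.

\subsection{Main results}
Section~\ref{s:prelim} introduces the pseudo-gradient and the coupling. In Section~\ref{s:Stein} we combine them to prove a Harnack inequality, which Section~\ref{s:gradient} turns into a gradient estimate. Section~\ref{s:entropy} contains the applications to entropy, volume growth and displacement.

Let us recall what was known for graphs of bounded degree satisfying \eqref{Oll}. Jost, M\"unch and Rose \cite{JMR19} proved the Liouville property. M\"unch \cite{Mun23} proved
\begin{equation}\label{eq:Munch}
\||DP_tf|\|_\infty\le Ct^{-1/2}\|f\|_\infty.
\end{equation}
Salez \cite{Sal22} showed that these graphs cannot form an expander family, and a quantitative version is in \cite{MS23}. Hutchcroft and M\"unch \cite{HM25} proved that on a finite graph the average over $x$ of $\log\sharp B(x,r)$ is at most $\exp(C\sqrt{\log r})$. They also proved that the mean square displacement of the stationary walk after $n$ steps is at most $n\exp(C\sqrt{\log n})$. Zhou \cite{Zhou26}, working with the entropy of the heat kernel, obtained subexponential growth and near-diffusive displacement at every vertex. To our knowledge, no polynomial bound was known in this generality.

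\begin{thm}\label{thm:growth}
Let $G$ be an admissible graph satisfying \eqref{BM}. There are constants $N$ and $C$, depending only on $\eta$, such that for all $x\in V$ and $r,t\ge1$,
\[
\sharp B(x,r)\le CA^3r^N,\qquad p_t(x,x)\ge (CA)^{-1}t^{-N}.
\]
In particular, a graph with degrees at most $d_{\max}$ and non-negative Ollivier curvature has polynomial growth, with constants depending only on $d_{\max}$.
\end{thm}

The lattices $\Z^n$ show that $N$ must depend on the degree.

\medskip
Our second result concerns the heat semigroup. On a manifold with non-negative Ricci curvature, Hamilton's estimate \cite{Ham93} bounds the gradient of $u=P_tf$, where $0<f\le1$, by $t^{-1/2}u\sqrt{\log(1/u)}$. The factor $u$, which is absent from \eqref{eq:Munch}, relies on the chain rule.

On graphs, Dungey \cite{Dun08} replaced the chain rule by an exact identity involving a pseudo-gradient. Chen, Coulhon and Hua \cite{CCH20} observed that the pseudo-gradient becomes comparable to $|Df|^2$ once it is symmetrized over each edge. Using Stein's argument \cite{Ste70}, they deduced that every graph with a bounded Laplacian satisfies
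\begin{equation}\label{eq:CCH}
\||DP_tf|\|_{\ell^p(E,\mu)}\le C_pt^{-1/2}\|f\|_{\ell^p(V,\nu)},\quad 1<p\le2.
\end{equation}
We show that under \eqref{Oll} this estimate holds edge by edge.

\begin{thm}\label{thm:gradient}
Let $G$ be an admissible graph and $p\in(1,\infty)$. Then for all bounded $f$, all $t>0$ and all $x\sim y$,
\begin{equation}\label{PGp}\tag{$PG_p$}
|P_tf(x)-P_tf(y)|\le C_pt^{-1/2}\big(P_t|f|^p(x)+P_t|f|^p(y)\big)^{1/p}.
\end{equation}
\end{thm}

Summing $p$-th powers over the edges gives back \eqref{eq:CCH}. For $p=1$, \eqref{PGp} already fails on $\Z$.

\medskip
Finally, we consider the entropy $H(t,x):=-\sum_zp_t(x,z)\log p_t(x,z)$ and the displacement of the walk.

\begin{thm}\label{thm:walk}
Let $G$ be an admissible graph, $x\in V$ and $t\ge1$.
\begin{enumerate}
\item[(a)] $H(t,x)\le C(1+\log t)$.
\item[(b)] If \eqref{BM} holds, then
\[
\EE_x\,d(x,Z_t)^2\le C_A\,t\log(2t),\qquad
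\int_1^t\frac{\EE_x\,d(x,Z_s)^2}{s}\,\frac{ds}s\le C_A\log(2t).
\]
\item[(c)] If $V$ is finite and $Z_0$ has law $\nu/\nu(V)$, then $\EE\,d(Z_0,Z_t)^2\le Ct$. The same bound holds for every starting point if the weight-preserving automorphisms of $G$ act transitively on $V$.
\end{enumerate}
\end{thm}

Parts (a) and (c) have the sharp order, as $\Z$ shows. The second inequality in (b) says that from every vertex the walk is diffusive at most scales. We do not prove volume doubling, and we do not remove the logarithm from the first inequality in (b). Our exponent $N$ is very large, and we have not tried to optimize it.

\medskip
Our argument resembles the method of \cite{Dun08,CCH20} at the endpoint $p=1$. The first step is to integrate the pseudo-gradient along a coupling of two walks. At each scale, either the walks meet with probability bounded below, or a large amount of entropy is dissipated. Stein's argument bounds the total dissipation, and this gives a Harnack inequality. A barrier argument then leads to \eqref{PGp}. In the last step, the symmetrization on edges converts \eqref{PGp} into a bound $C/t$ for the production of entropy.

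Several ingredients come from earlier work. The modification of an optimal coupling in Lemma~\ref{lem:coupling} follows \cite{JMR19,Mun23,MS23}. Harnack inequalities obtained by changing the law of a coupling go back to Arnaudon, Thalmaier and Wang \cite{ATW06}. Passing from a small oscillation to a Lipschitz bound by means of a concave barrier is the method of Ishii and Lions \cite{IL90}. Entropy was applied to the present problem in \cite{Sal22,HM25,Zhou26}. Its relation to gradients and to displacement is classical, see \cite{Nash58,KV83,EK10,BDKY15}, and applying the heat operator to it in the base point is familiar from \cite{Bam20}. The main new step is the one-scale estimate of Lemma~\ref{lem:scale}, with an arbitrarily small coefficient in front of the entropy, together with its summation over scales.

\section{Preliminaries}\label{s:prelim}

Throughout the rest of the paper, $G$ is admissible.

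The pseudo-gradient of \cite{Dun08,CCH20} is $\Gamma_p(u)=pu\Delta u-u^{2-p}\Delta(u^p)$. For $u>0$, the quotient $\Gamma_p(u)/((p-1)u)$ converges as $p\to1$ to
\[
\Gamma(u):=(1+\log u)\Delta u-\Delta(u\log u).
\]
Explicitly,
\[
\Gamma(u)(x)=\sum_yq(x,y)\gamma(u(x),u(y)),\qquad
\gamma(\alpha,\beta):=\beta\log\frac\beta\alpha-\beta+\alpha\ge0.
\]
If $u>0$ solves $\partial_tu=-\Delta u$, then
\begin{equation}\label{eq:Stein}
(\partial_t+\Delta)(u\log u)=-\Gamma(u).
\end{equation}
The next lemma is the endpoint form of the symmetrization lemma of \cite{CCH20}.

\begin{lemma}\label{lem:sym}
Let $\alpha,\beta>0$ and $w:=|\alpha-\beta|/(\alpha+\beta)$. Then
\[
\gamma(\alpha,\beta)+\gamma(\beta,\alpha)=(\alpha-\beta)\log\frac\alpha\beta\ \ge\ 2(\alpha+\beta)w^2.
\]
If $w\le\frac12$, the left-hand side is at most $3(\alpha+\beta)w^2$.
\end{lemma}

\begin{proof}
The identity is immediate, and its value is $(\alpha+\beta)w\log\frac{1+w}{1-w}$. The function $\log\frac{1+w}{1-w}$ is convex on $[0,1)$ and vanishes at $0$ with slope $2$. Its value at $\frac12$ is $\log3<\frac32$.
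\end{proof}

We need some crude bounds on the kernel. By \eqref{BLap}, $I-\Delta$ is a Markov operator, and $P_t=e^{-t}\sum_n\frac{t^n}{n!}(I-\Delta)^n$. Thus $d(Z_0,Z_t)$ is dominated by a Poisson variable of mean $t$. Together with \eqref{Ell}, this gives
\begin{equation}\label{eq:crude}
e^{-t}\frac{(\eta t)^k}{k!}\le p_t(x,z)\le\frac{t^k}{k!},\qquad k=d(x,z).
\end{equation}
There are at most $\eta^{-k}$ vertices at distance $k$ from $x$. Consequently the series in Section~\ref{s:entropy} converge absolutely, uniformly in $x$ and locally uniformly in $t>0$. They may be rearranged and differentiated term by term.

We shall also use the standard entropy inequality. Let $\rho\ge0$ be a random variable with $\EE\rho=1$, and let $b=\EE[\rho\log\rho]$. Then $b\ge0$, and for every random variable $\xi\geq0$,
\begin{equation}\label{eq:ent}
\EE[\rho\xi]\le b+\log\EE e^\xi.
\end{equation}
Taking $\xi=L1_F$, where $F$ is an event and $L>0$, we get
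\begin{equation}\label{eq:ent2}
\PP(F)\le e^{-L}\quad\Longrightarrow\quad\EE[\rho;F]\le\frac{b+1}L.
\end{equation}

The curvature assumption enters only through the following lemma.

\begin{lemma}\label{lem:coupling}
Let $x\ne y$, and let $x^+$ be a neighbor of $x$ with $d(x^+,y)=d(x,y)-1$. There are rates $c_{xy}(x',y')\ge0$, indexed by the pairs $(x',y')\neq(x,y)$ in $B(x,1)\times B(y,1)$, such that
\begin{enumerate}
\item[(i)] $\sum_{y'}c_{xy}(x',y')=q(x,x')$ for $x'\ne x$, and $\sum_{x'}c_{xy}(x',y')=q(y,y')$ for $y'\ne y$;
\item[(ii)] $\sum_{x',y'}c_{xy}(x',y')\big(d(x',y')-d(x,y)\big)\le0$;
\item[(iii)] $c_{xy}(x^+,y)\ge\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{Oll} along a geodesic. For small $h$, the triangle inequality gives $W(m_x^h,m_y^h)\le d(x,y)$. Dividing an optimal plan by $h$, we obtain rates satisfying (i) and (ii).

Now replace each move to $(x^+,y')$, where $y'\ne y$, by two moves with the same rate, one to $(x^+,y)$ and one to $(x,y')$. This preserves (i). It also preserves (ii), because
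\[
-1+\big(d(x,y')-d(x,y)\big)\le d(x^+,y')-d(x,y).
\]
After the replacement, $c_{xy}(x^+,y)=q(x,x^+)\ge\eta$.
\end{proof}

Fix such a choice for every ordered pair $x\ne y$. Let $(X_s,Y_s)$ be the Markov chain on $V\times V$ with these rates off the diagonal, and let the two coordinates move together on the diagonal. Denote its generator by $\LL$ and its filtration by $(\FF_s)$, and set
\[
d_s:=d(X_s,Y_s),\qquad\tau:=\inf\{s:d_s=0\}.
\]
The total jump rate is at most $2$, and each jump changes $d_s$ by at most $2$. By (i), each coordinate is a copy of the random walk. Moreover, $P_{t-s}f(X_s)$ and $P_{t-s}f(Y_s)$ are $(\FF_s)$-martingales on $[0,t]$ for bounded $f$.

Let $r\ge1$. Since $e^v\le1+v+2v^2$ for $|v|\le2$, property (ii) gives $\LL e^{d/r}\le16r^{-2}e^{d/r}$. Hence
\begin{equation}\label{eq:expmoment}
\EE\exp(d_{r^2}/r)\le e^{17}\quad\text{whenever }d_0\le r.
\end{equation}

\section{Stein's argument along a coupling}\label{s:Stein}

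We begin with an estimate at a single scale. Suppose that the coupling is weighted by a density that depends on $Y$ alone. If the entropy of this density is bounded, the weight cannot prevent the walks from meeting, since $X$ may still approach $Y$ by itself.

\begin{lemma}\label{lem:scale}
For every $\eps\in(0,1)$ there is $K_\eps>0$ with the following property. Let $1\le d_0\le r$, and let $\rho\ge0$ be a bounded function of $Y_{r^2}$ with $\EE\rho=1$. Then $\xi:=\log\max\{2,d_{r^2}/r\}$ satisfies
\[
\EE[\rho\xi]\le\eps\,\EE[\rho\log\rho]+K_\eps\,\EE[\rho;\tau\le r^2].
\]
\end{lemma}

\begin{proof}
Put $b=\EE[\rho\log\rho]$. By \eqref{eq:expmoment}, there is $B=B(\eps)>0$ such that $\EE e^{2\xi/\eps}\le e^B$. So \eqref{eq:ent} gives
\[
\EE[\rho\xi]\le\frac\eps2(b+B).
\]
If $b\ge B$, we are done. Assume that $b<B$. Then $\EE[\rho\xi]\le B$, and it suffices to bound $\EE[\rho;\tau\le r^2]$ from below in terms of $\eps$ and $\eta$.

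Let $L:=4(B+1)$, $\beta:=e^L$ and $v:=\beta/r$. Let $\wt\PP$ be the law of the chain in which the rate of the move $(x,y)\to(x^+,y)$ is increased by $v$, for all $x\ne y$. The jump rates of $Y$ do not change, so $Y$ has the same law under $\PP$ and $\wt\PP$. In particular,
\[
\wt\EE\rho=1,\qquad\wt\EE[\rho\log\rho]=b.
\]
By Lemma~\ref{lem:coupling}(ii), the process $d_{s\wedge\tau}+v(s\wedge\tau)$ is a $\wt\PP$-supermartingale. Therefore $\wt\EE[\tau\wedge r^2]\le r/v=r^2/\beta$, and
\begin{equation}\label{eq:push1}
\wt\PP(\tau>r^2)\le e^{-L}.
\end{equation}

For $s\le\tau$, let $a_s\ge\eta$ be the original rate of the modified move at the state $(X_{s-},Y_{s-})$. The density of $\wt\PP$ with respect to $\PP$ on $\FF_{r^2}$ is
\[
R=e^{-v(\tau\wedge r^2)}\prod_s\Big(1+\frac v{a_s}\Big),
\]
where the product runs over the times $s\le\tau\wedge r^2$ at which this move is made. Observe that
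\[
R^2\exp\Big(-\int_0^{\tau\wedge r^2}\frac{v^2}{a_s}\,ds\Big)
\]
is the density obtained by increasing the same rate by $2v+v^2/a_s$ instead. It has mean one, so $\wt\EE R=\EE R^2\le e^{\beta^2/\eta}$. With $R_0:=e^{L+\beta^2/\eta}$, Markov's inequality gives
\begin{equation}\label{eq:push2}
\wt\PP(R>R_0)\le e^{-L}.
\end{equation}

Apply \eqref{eq:ent2} under $\wt\PP$ to the events in \eqref{eq:push1} and \eqref{eq:push2}. Each of them carries $\rho$-mass at most $\frac14$. Hence
\[
\frac12\le\wt\EE[\rho;\tau\le r^2,\,R\le R_0]\le R_0\,\EE[\rho;\tau\le r^2].
\]
The lemma follows with $K_\eps=2BR_0$.
\end{proof}

Summing over scales gives the following Harnack inequality. It is essential that $\theta$ can be taken small.

\begin{prop}\label{prop:Harnack}
For $\theta,\sigma\in(0,1)$ there is $c_1=c_1(\eta,\theta,\sigma)\in(0,\frac12)$ such that, for all $0\le f\le1$, $t>0$ and $x,y\in V$,
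\[
d(x,y)\le c_1\sqrt t\,\big(P_tf(y)\big)^\theta\quad\Longrightarrow\quad P_tf(x)\ge(1-\sigma)P_tf(y).
\]
\end{prop}

\begin{proof}
Set $\eps:=\theta\sigma$ and $c_1:=\frac12e^{-K_\eps/\sigma}$. We may assume that $x\ne y$. Replacing $f$ by $(f+\delta)/(1+\delta)\ge f$ and letting $\delta\to0$, we may also assume that $\inf f>0$.

Start the coupling at $(x,y)$, and put
\[
M_s:=P_{t-s}f(Y_s),\qquad g_s:=\Gamma(P_{t-s}f)(Y_s)\ge0.
\]
By \eqref{eq:Stein}, the process $M_s\log M_s-\int_0^sg_{s'}\,ds'$ is a bounded martingale on $[0,t]$. Thus, for stopping times $S\le S'\le t$,
\begin{equation}\label{eq:stage}
\EE\Big[M_{S'}\log\frac{M_{S'}}{M_S}\,\Big|\,\FF_S\Big]=\EE\Big[\int_S^{S'}g_s\,ds\,\Big|\,\FF_S\Big].
\end{equation}
Since $M_t\le1$, the total dissipation satisfies
\begin{equation}\label{eq:budget}
\EE\int_0^tg_s\,ds\le M_0\log\frac1{M_0}.
\end{equation}

Define $T_0:=0$, $r_0:=d(x,y)<\sqrt t/2$, and
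\[
T_{j+1}:=T_j+r_j^2,\qquad r_{j+1}:=\max\{2r_j,d_{T_{j+1}}\}.
\]
Let $J$ be the first index $j$ such that $\tau\le T_j$ or $r_j>\sqrt t/2$. The $r_j$ at least double at each step, so $J$ is bounded and $T_J\le\frac43\cdot\frac t4<t$.

On the event $\{j<J\}\in\FF_{T_j}$ we have $1\le d_{T_j}\le r_j$. Given $\FF_{T_j}$, the variable $\rho=M_{T_{j+1}}/M_{T_j}$ is a bounded function of $Y_{T_{j+1}}$ with mean one. By the strong Markov property, Lemma~\ref{lem:scale} applies conditionally, with $r=r_j$ and $\xi=\log(r_{j+1}/r_j)$. Multiply the resulting inequality by $M_{T_j}1_{\{j<J\}}$ and take expectations. Using \eqref{eq:stage} and the martingale property of $M$, we obtain
\begin{align*}
\EE\Big[M_t\log\frac{r_{j+1}}{r_j};\,j<J\Big]
&\le\eps\,\EE\Big[\int_{T_j}^{T_{j+1}}g_s\,ds;\,j<J\Big]\\
&\quad+K_\eps\,\EE\big[M_t;\,j<J,\ T_j<\tau\le T_{j+1}\big].
\end{align*}
The events in the last term are disjoint as $j$ varies. Summing over $j$ and using \eqref{eq:budget} gives
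\[
\EE\Big[M_t\log\frac{r_J}{r_0}\Big]\le M_0\Big(\eps\log\frac1{M_0}+K_\eps\Big).
\]

We always have $r_J\ge r_0$. On $\{\tau>t\}$ we have $r_J>\sqrt t/2$, and the hypothesis on $d(x,y)$ yields
\[
\log\frac{r_J}{r_0}\ge\theta\log\frac1{M_0}+\frac{K_\eps}\sigma=\frac1\sigma\Big(\eps\log\frac1{M_0}+K_\eps\Big).
\]
Hence $\EE[M_t;\tau>t]\le\sigma M_0$. Finally,
\[
P_tf(y)-P_tf(x)=\EE[f(Y_t)-f(X_t)]\le\EE[M_t;\tau>t]\le\sigma P_tf(y).\qedhere
\]
\end{proof}

\section{Pointwise gradient estimates on edges}\label{s:gradient}

Let $f$ be bounded with $\inf f>0$, and write $u_s:=P_sf$. Define
\[
\Lambda(s):=\sup\Big\{\Big|\frac{u_s(x)}{u_s(y)}-1\Big|:\ x,y\in V,\ x\sim y\Big\}.
\]
The next lemma shows that a bound for $\Lambda$ can be halved as long as $u$ has small relative oscillation at the corresponding scale. We fix
\[
C_0:=\frac{56}\eta,\qquad\sigma_0:=\frac\eta{48C_0}.
\]

\begin{lemma}\label{lem:halving}
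Let $0<\ell\le\sigma_0$, $\lambda:=C_0\ell$ and $t\ge\lambda^{-2}$. Suppose that for every $s\in[t-\lambda^{-2},t]$,
\[
\Lambda(s)\le\ell,\qquad\text{and}\qquad u_s(x)\ge(1-\sigma_0)u_s(y)\ \text{ whenever }d(x,y)\le3/\lambda.
\]
Then $\Lambda(t)\le\ell/2$.
\end{lemma}

\begin{proof}
Note that $\lambda\le1$. Put $\omega(k):=1-e^{-\lambda k}$ and $F(s,x,y):=u_{t-s}(y)\,\omega(d(x,y))$ for $0\le s\le\lambda^{-2}$.

Fix $x,y$ with $1\le k:=d(x,y)\le1/\lambda$. For a move to $(x',y')$, write $j=d(x',y')-k$. Since $u$ solves the heat equation, Lemma~\ref{lem:coupling}(i) gives
\[
(\partial_s+\LL)F(s,x,y)=e^{-\lambda k}\sum_{x',y'}c_{xy}(x',y')\,u_{t-s}(y')\,(1-e^{-\lambda j}).
\]
We have $1-e^{-\lambda j}\le\lambda j$ for all $j$, and $1-e^{-\lambda j}\le\lambda j-\lambda^2/2$ for $j=-1$. So Lemma~\ref{lem:coupling}(ii) and (iii) imply
\[
\sum_{x',y'}c_{xy}(x',y')(1-e^{-\lambda j})\le-\frac{\eta\lambda^2}2.
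\]
Moreover, $|1-e^{-\lambda j}|\le7\lambda$ and $|u_{t-s}(y')-u_{t-s}(y)|\le\ell u_{t-s}(y)$, and the total rate is at most $2$. As $14\ell\lambda=\eta\lambda^2/4$ and $e^{-\lambda k}\ge\frac13$, we conclude that
\begin{equation}\label{eq:barrier}
(\partial_s+\LL)F(s,x,y)\le e^{-\lambda k}u_{t-s}(y)\Big(-\frac{\eta\lambda^2}2+14\ell\lambda\Big)\le-\frac{\eta\lambda^2}{12}u_{t-s}(y).
\end{equation}

Now start the coupling at a pair $x\sim y$. Put $M_s:=u_{t-s}(Y_s)$ and
\[
S:=\tau\wedge\lambda^{-2}\wedge\inf\{s:d_s>1/\lambda\}.
\]
By \eqref{eq:barrier}, the process $M_s\big(\omega(d_s)+\eta\lambda^2s/12\big)$, stopped at $S$, is a supermartingale. Its initial value is at most $\lambda u_t(y)$. On $\{S<\tau\}$, either $S=\lambda^{-2}$ or $d_S>1/\lambda$. In both cases the factor in parentheses is at least $\eta/12$ at time $S$. Therefore
\[
\EE[M_S;S<\tau]\le\frac{12\lambda}\eta u_t(y).
\]
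Since $d_S\le1/\lambda+2\le3/\lambda$, the second hypothesis gives
\[
u_t(y)-u_t(x)=\EE\big[u_{t-S}(Y_S)-u_{t-S}(X_S)\big]\le\sigma_0\,\EE[M_S;S<\tau]\le\frac\ell4u_t(y).
\]
The same holds with $x$ and $y$ exchanged. Thus
\[
1-\frac\ell4\le\frac{u_t(x)}{u_t(y)}\le\Big(1-\frac\ell4\Big)^{-1}\le1+\frac\ell2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:Hamilton}
Let $\theta\in(0,1)$. For all $0\le f\le1$, $t>0$ and $x\sim y$,
\[
|P_tf(x)-P_tf(y)|\le C_\theta t^{-1/2}\big(P_tf(x)+P_tf(y)\big)^{1-\theta}.
\]
\end{prop}

\begin{proof}
Assume first that $0<a\le f\le1$. Let $c_1=c_1(\eta,\theta,\sigma_0/2)$ and $r:=c_1a^\theta\sqrt{t/2}$. We claim that
\begin{equation}\label{eq:claim}
|u_t(x)-u_t(y)|\le r^{-1}\max\{u_t(x),u_t(y)\}.
\end{equation}
This is trivial if $r<1$, so let $r\ge1$. By Proposition~\ref{prop:Harnack},
\[
u_s(z)\ge(1-\sigma_0/2)u_s(z')\quad\text{whenever }s\ge t/2\text{ and }d(z,z')\le r.
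\]
In particular, $\Lambda(s)\le\sigma_0$ for $s\ge t/2$.

Put $\ell_j:=2^{-j}\sigma_0$ and $\lambda_j:=C_0\ell_j$, and let $n\ge0$ be the first index such that $3/\lambda_n>r$. By Lemma~\ref{lem:halving} and induction, for $0\le j\le n$ we have
\[
\Lambda(s)\le\ell_j\quad\text{for all }s\ge\frac t2+\sum_{i<j}\lambda_i^{-2}.
\]
Since $\sum_{i<n}\lambda_i^{-2}\le\frac43(r/3)^2\le t/2$, we get $\Lambda(t)\le\ell_n<3/(C_0r)\le1/r$. This proves \eqref{eq:claim}.

Now let $0\le f\le1$ with $f\not\equiv0$, and put $m:=P_tf(x)+P_tf(y)\in(0,2]$. Apply \eqref{eq:claim} to $(f+m)/3$, with $a=m/3$. The image of this function under $P_t$ is at most $2m/3$ at $x$ and at $y$, and the result follows.
\end{proof}

For a fixed edge $\{x,y\}$ and $t>0$, define a measure $m_t$ of total mass $2$ and a function $w_t$ on $V$ by
\[
m_t(z):=p_t(x,z)+p_t(y,z),\qquad w_t(z):=\frac{|p_t(x,z)-p_t(y,z)|}{m_t(z)}.
\]

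\begin{lemma}\label{lem:moments}
For every real $k\ge1$ and every $t>0$, we have $\sum_zw_t(z)^km_t(z)\le C_kt^{-k/2}$.
\end{lemma}

\begin{proof}
For $s>0$, let $U:=\{z:p_t(y,z)-p_t(x,z)>s\,m_t(z)\}$. Proposition~\ref{prop:Hamilton}, with $f=1_U$ and $\theta=1/(k+1)$, gives
\[
s\,m_t(U)\le C_kt^{-1/2}m_t(U)^{1-\theta}.
\]
The same holds with $x$ and $y$ exchanged. Hence
\[
m_t(\{w_t>s\})\le\min\big\{2,\ C_k(s\sqrt t)^{-k-1}\big\}.
\]
It remains to integrate this bound against $ks^{k-1}ds$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:gradient}]
Let $p'=p/(p-1)$. By H\"older's inequality,
\[
|P_tf(x)-P_tf(y)|\le\sum_z|f|w_tm_t\le\Big(\sum_zw_t^{p'}m_t\Big)^{1/p'}\Big(\sum_z|f|^pm_t\Big)^{1/p}.
\]
Lemma~\ref{lem:moments} bounds the first factor by $C_pt^{-1/2}$.
\end{proof}

\section{Entropy, volume growth and displacement}\label{s:entropy}

We now apply \eqref{eq:Stein} to the heat kernel, first in the starting point and then in the end point. For each $z$, the function $p_t(\cdot,z)$ solves the heat equation. Summing over $z$, we get
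\begin{equation}\label{eq:backward}
(\partial_t+\Delta)H(t,x)=\mathcal I(t,x):=\sum_{y}q(x,y)\sum_z\gamma\big(p_t(x,z),p_t(y,z)\big).
\end{equation}

\begin{lemma}\label{lem:production}
For all $t\ge1$ and $x\in V$, we have $H(1,x)\le C$ and $0\le\mathcal I(t,x)\le C/t$.
\end{lemma}

\begin{proof}
Fix $y\sim x$ and put $\psi(z):=t+C(1+d(x,z))^2$. For a suitable $C$, the lower bound in \eqref{eq:crude} shows that both $\log(1/p_t(x,z))$ and $\log(1/p_t(y,z))$ lie in $[0,\psi(z)]$. The Poisson bound on the displacement gives
\[
\sum_z\psi^2m_t\le Ct^4.
\]
Taking $t=1$ yields $H(1,x)\le C$.

Since $\gamma\ge0$, we may bound $\gamma$ by its symmetrization. By Lemma~\ref{lem:sym} and the Cauchy--Schwarz inequality,
\begin{align*}
\sum_z\gamma\big(p_t(x,z),p_t(y,z)\big)
&\le3\sum_zw_t^2m_t+\sum_{z:\,w_t(z)>1/2}\psi\,m_t\\
&\le3\sum_zw_t^2m_t+\Big(2^{12}\sum_zw_t^{12}m_t\Big)^{1/2}\Big(\sum_z\psi^2m_t\Big)^{1/2}.
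\end{align*}
By Lemma~\ref{lem:moments} with $k=2$ and $k=12$, this is at most $Ct^{-1}+Ct^{-3}t^2$. Summing over $y$ and using \eqref{BLap} completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:walk}(a)]
By \eqref{eq:backward}, Duhamel's formula and Lemma~\ref{lem:production},
\[
H(t,\cdot)=P_{t-1}H(1,\cdot)+\int_1^tP_{t-s}\mathcal I(s,\cdot)\,ds\le C+C\log t.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:growth}]
Reversibility gives $\nu_xp_t(x,z)=\nu_zp_t(z,x)$. By \eqref{BM} and Jensen's inequality,
\[
p_{2t}(x,x)\ge A^{-1}\sum_zp_t(x,z)^2\ge A^{-1}e^{-H(t,x)}.
\]
Combine this with Theorem~\ref{thm:walk}(a), and use $p_t(x,x)\ge e^{-t}$ for $1\le t\le2$. We find $N_0=N_0(\eta)\ge1$ such that
\begin{equation}\label{eq:return}
p_t(x,x)\ge cA^{-1}t^{-N_0},\quad\forall t\ge1.
\end{equation}

Apply Proposition~\ref{prop:Harnack} to $f=1_{\{x\}}$, with $\sigma=\frac12$ and $\theta=1/(4N_0)$. In view of \eqref{eq:return}, there is $c_2=c_2(\eta)\in(0,1)$ such that
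\[
p_t(z,x)\ge\tfrac12p_t(x,x)\quad\text{whenever }t\ge1\text{ and }d(x,z)\le c_2A^{-\theta}t^{1/4}.
\]
Given $r\ge1$, choose $t=(A^\theta r/c_2)^4$. Then
\[
\tfrac12p_t(x,x)\,\sharp B(x,r)\le\sum_zp_t(z,x)\le A\sum_zp_t(x,z)=A.
\]
Using \eqref{eq:return} once more, we obtain $\sharp B(x,r)\le CA^2t^{N_0}\le CA^3r^{4N_0}$. The theorem holds with $N=4N_0$.
\end{proof}

\begin{rem}
Let $G$ be as in Theorem~\ref{thm:growth}, with $n<\infty$ vertices. Its diameter is then at least $c_An^{1/N}$, and its spectral gap satisfies $\lambda_1\le C_An^{-1/N}$. For the second claim, compare \eqref{eq:return} with the trace bound
\[
\frac1n\sum_xp_t(x,x)\le\frac1n+e^{-\lambda_1t}
\]
at the time $t$ for which $cA^{-1}t^{-N_0}=2/n$. If $t\ge1$, this gives $\lambda_1\le t^{-1}\log n$. Otherwise $n\le C_A$, and we use $\lambda_1\le2$.
\end{rem}

\begin{proof}[\bf Proof of Theorem~\ref{thm:walk}(b) and (c)]
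In all the cases considered, \eqref{BM} holds for some $A$. Fix $x$ and put $h_t(z):=p_t(x,z)/\nu_z$. By reversibility, $h_t$ solves the heat equation in $z$. Let
\[
H_\nu(t,x):=-\sum_z\nu_zh_t(z)\log h_t(z)=H(t,x)+P_t(\log\nu)(x).
\]
Sum \eqref{eq:Stein} against $\nu$. The Laplacian of a function in $\ell^1(V,\nu)$ has total sum zero, so $\partial_tH_\nu=\sum_z\nu_z\Gamma(h_t)(z)$. We now symmetrize over each edge, as in \cite{CCH20}. Lemma~\ref{lem:sym} gives
\begin{equation}\label{eq:forward}
\partial_tH_\nu(t,x)\ge2\sum_{\{z,z'\}\in E}\mu_{zz'}\frac{(h_t(z)-h_t(z'))^2}{h_t(z)+h_t(z')}.
\end{equation}

Let $\phi(z):=1+d(x,z)$ and $R(t,x):=(\EE_x\phi(Z_t)^2)^{1/2}$. For $z\sim z'$ we have $|\phi(z)^2-\phi(z')^2|\le3\min\{\phi(z),\phi(z')\}$. Summation by parts, the Cauchy--Schwarz inequality, \eqref{eq:forward} and \eqref{BLap} yield
\begin{align*}
\partial_t(R^2)&=-\sum_{\{z,z'\}\in E}\mu_{zz'}\big(h_t(z)-h_t(z')\big)\big(\phi(z)^2-\phi(z')^2\big)\\
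&\le\Big(\frac12\partial_tH_\nu\Big)^{1/2}\Big(9\sum_{z}\sum_{z'}\mu_{zz'}h_t(z)\phi(z)^2\Big)^{1/2}
\le3R\,(\partial_tH_\nu)^{1/2}.
\end{align*}
The Poisson bound gives $R(1,x)\le3$. Therefore
\begin{equation}\label{eq:displacement}
R(t,x)\le3+2\int_1^t\big(\partial_sH_\nu(s,x)\big)^{1/2}ds.
\end{equation}

By part (a) and \eqref{BM},
\[
\int_1^t\partial_sH_\nu(s,x)\,ds\le H(t,x)+\log A\le C_A\log(2t).
\]
The first inequality in (b) now follows from \eqref{eq:displacement} and the Cauchy--Schwarz inequality. The second follows from \eqref{eq:displacement} and Hardy's inequality
\[
\int_1^t\Big(\frac1s\int_1^sg\Big)^2ds\le4\int_1^tg^2.
\]

For (c), note that $P_t(\log\nu)$ solves the heat equation. Hence $(\partial_t+\Delta)H_\nu=\mathcal I$ by \eqref{eq:backward}. If $V$ is finite and $\pi=\nu/\nu(V)$, then $\Delta H_\nu$ has $\pi$-mean zero, and Lemma~\ref{lem:production} gives
\[
\sum_x\pi_x\,\partial_sH_\nu(s,x)\le\frac Cs,\quad\forall s\ge1.
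\]
Applying Minkowski's inequality in $\ell^2(V,\pi)$ to \eqref{eq:displacement}, we get
\[
\|R(t,\cdot)\|_{\ell^2(V,\pi)}\le3+C\int_1^ts^{-1/2}ds\le C\sqrt t.
\]
In the transitive case, $H_\nu(s,\cdot)$ is constant. Thus $\partial_sH_\nu=\mathcal I\le C/s$ at every vertex, and \eqref{eq:displacement} applies directly.
\end{proof}

\begin{rem}
The displacement bounds pass to the discrete time walk $(\xi_n)$ with transition operator $I-h\Delta$, where $h\in(0,1]$. Indeed, $Z_{hn}$ can be realized as $\xi_{\mathsf N}$, where $\mathsf N$ is an independent Poisson variable of mean $n$. Then
\[
d(\xi_0,\xi_n)\le d(Z_0,Z_{hn})+|\mathsf N-n|,\qquad\EE|\mathsf N-n|^2=n.
\]
In particular, Theorem~\ref{thm:walk}(c) removes the factor $\exp(C\sqrt{\log n})$ from the displacement bound of \cite{HM25} for finite graphs.
\end{rem}

The last example explains the role of \eqref{BM}, which is not needed in Theorem~\ref{thm:gradient} or Theorem~\ref{thm:walk}(a).

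\begin{example}
On $\Z$, take $\nu_i=2^i$ and $\mu_{i,i+1}=2^{i+1}/3$, so that $q(i,i+1)=\frac23$ and $q(i,i-1)=\frac13$. Translation gives a coupling that preserves distances, so this graph is admissible. However, the $\nu$-measure of balls grows exponentially, the return probability decays exponentially, and the walk has positive speed.
\end{example}

\end{document}
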